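\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Pq}{\mathsf P}
\newcommand{\Eq}{\mathsf E}
\newcommand{\En}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Asymptotic behaviour of the simple random walk\\
on the randomly oriented Manhattan lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the two components of the simple random walk on $\Z^2$ when every
horizontal and every vertical line carries an independent random orientation.
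For each component we prove that the distance from the origin, the maximal
deviation and the maximal span in $n$ steps are of order $n^{2/3}$, for all
moments and up to multiplicative constants. In particular the mean square
displacement is of order $n^{4/3}$, as predicted by Redner and conjectured by
Ledger, T\'oth and Valk\'o. We also show that the walk dimension is $3/2$.
\end{abstract}

\section{Introduction and main results}
\label{sec:intro}

The randomly oriented Manhattan lattice is the graph $\Z^2$ in which each
horizontal and each vertical line is a one-way street, the directions being
decided by independent fair coins. At each step the walker picks at random one
of the two streets through its position and follows it to the next corner.
The model was proposed by Redner \cite{Red}, and studied further in
\cite{BGKPR}, as an isotropic version of the layered medium of Matheron and de
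Marsily \cite{MdM}. These papers predict a displacement of order $n^{2/3}$.
Ledger, T\'oth and Valk\'o \cite{LTV} proved that the walk is superdiffusive:
in continuous time, the Laplace transform of the mean square displacement lies
between constant multiples of $\lambda^{-9/4}$ and $\lambda^{-5/2}$ as
$\lambda\to0$. This corresponds to a growth between $t^{5/4}$ and $t^{3/2}$,
and they conjectured that the true order is $t^{4/3}$. We know of no
improvement of their bounds. Transience, which also follows from our estimates,
is to our knowledge due to Bou-Rabee and Peres \cite{BP}.

The drift of this walk is divergence free. Such walks are diffusive when the
stream function is stationary and square integrable (Kozma and T\'oth
\cite{KT}, see also \cite{Toth}). For diffusions with a logarithmically
correlated stream function the corrections have been determined in
\cite{CHT,CMOW,ABK1}, and Armstrong, Bou-Rabee and Kuusi \cite{ABK2} obtain a
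power law when the Hurst exponent of the stream function is sufficiently small.
On the Manhattan lattice that exponent is $1/2$ and there is no small parameter.

In this paper we prove the conjecture. If $S_n=(S_n^x,S_n^y)$ is the position
at time $n$, then for every $p>0$ there are $c_p,C_p\in(0,\infty)$ such that,
averaging over the walk and the orientations,
\begin{equation}\label{eq:main}
c_p\,n^{2p/3}\le\E\big[|S_n^x|^p\big]\le
\E\Big[\max_{i\le n}|S_i|^p\Big]\le C_p\,n^{2p/3},\qquad n\ge1.
\end{equation}

The quantities we study are those of Bertacchi's analysis of the comb \cite{Ber}. There the
two components are separated, the horizontal one is recovered from the time
that the vertical one spends on the backbone, and maximal deviations are
translated into exit times. Here every line is a backbone: if $u_y=\pm1$ is the
direction of the line at height $y$ and $L_n(y)$ counts the steps taken along
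it, then
\begin{equation}\label{eq:clock}
S_n^x=\sum_y u_y\,L_n(y).
\end{equation}
When the vertical span is $\ell$, this sum should have $\ell$ terms of size
$n/\ell$. This suggests $|S_n^x|\approx n/\sqrt\ell$, and by symmetry
$\ell\approx n^{2/3}$. The obstacle is that each component is the clock of the
other, so that neither is autonomous. We separate them in two places. For the
lower bound we prove an exact inequality between the horizontal distance and the
vertical span. For the upper bound we separate them in the stream function,
which is the difference of a function of $y$ and an independent function of $x$.

Section~\ref{sec:prelim} contains the definitions. In Section~\ref{sec:curves}
we freeze the vertical part of the stream function and use the horizontal part
to show that its level curves are forced to overlap heavily
(Proposition~\ref{th:overlap}). In Section~\ref{sec:harm} we show that the level
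curves of a harmonic function with too little energy would follow those of the
stream function. The two facts give the main estimate, Theorem~\ref{th:energy}:
an oscillation of size one at scale $L$ costs energy at least of order $\sqrt L$.
In Section~\ref{sec:maxdev} we deduce bounds for the Green function and the exit
times, the walk dimension (Corollary~\ref{th:dw}) and the upper bound in
\eqref{eq:main} (Theorem~\ref{th:upper}). The lower bound is
Theorem~\ref{th:all} in Section~\ref{sec:dist}. Section~\ref{sec:fr} collects
some remarks and the questions which remain open.

Several ingredients have a history. The quantity estimated in
Theorem~\ref{th:energy} is akin to the coarse-grained coefficients of
\cite{ABK1,ABK2}. The level curves of the stream function are those of corner
percolation, whose length exponent was computed by Pete \cite{Pete}; we need a
different statement, uniform in the level, and prove it directly. The dyadic
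summation in Lemma~\ref{th:follow} is that of Young's integral \cite{Young}.
Lemma~\ref{th:CR} is a Cram\'er--Rao inequality, in the spirit of the density
perturbations used for the exclusion process in \cite{BS}.

\section{Preliminaries}
\label{sec:prelim}

Let $u_y$, $v_x$ ($x,y\in\Z$) be independent and uniform on $\{-1,1\}$. Given
these variables, the walk moves from $(x,y)$ to $(x+u_y,y)$ or to $(x,y+v_x)$,
each with probability $1/2$. We write $\Pq_z,\Eq_z$ for its law and expectation
when it starts at $z$. The symbols $\Prob,\E$ include the average over the
environment, with $S_0=0$. The transition matrix $P$ is doubly stochastic, and
its transpose $P^*$ is the transition matrix of the environment $(-u,-v)$.

We use the maximum norm $|z|$ and the boxes $B(z,r)=\{z'\in\Z^2:|z'-z|\le r\}$.
Unless otherwise stated, the scales $r$ and $L$ belong to $\{1,2,4,\ldots\}$.
The positive constants $c,C$ may change from line to line.

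\begin{definition}
The horizontal maximal deviation and maximal span are
\[
D_n^x:=\max_{i\le n}|S_i^x|,\qquad M_n^x:=\max_{i,j\le n}(S_i^x-S_j^x),
\]
and $D_n^y,M_n^y$ are their vertical analogues. Moreover
$D_n:=\max_{i\le n}|S_i|$ and $T_n:=\min\{i:|S_i|>n\}$.
\end{definition}

A function $\theta$ is \emph{harmonic} at $z$ if $P\theta(z)=\theta(z)$. The walk
leaves every finite set, since it may go straight on. Hence the maximum
principle holds: if $\theta$ is harmonic on a finite set $A$, its values on $A$
are averages of its values at the outer neighbours of $A$. The \emph{energy}
$\En_A(\theta)$ is the sum of $(\theta(z)-\theta(z'))^2$ over the edges of $\Z^2$
with both ends in $A$. We put $\osc_A\theta=\max_A\theta-\min_A\theta$ and, when
the function is clear, $\osc(z,r)=\osc_{B(z,r)}\theta$.

\begin{definition}
$N(z,r)$ is the smallest number such that
\begin{equation}\label{eq:N}
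\osc(z,r)^2\le N(z,r)\,r^{-1/2}\,\En_{B(z,4r)}(\theta)
\end{equation}
for all $\theta:B(z,4r)\to\R$ which are harmonic on $B(z,4r-1)$. We write
$N_r=N(0,r)$, and $N^*(z,r)$ for the same quantity relative to $P^*$.
\end{definition}

By Cauchy--Schwarz along a path, $N(z,r)\le4r^{3/2}$. Both $N(z,r)$ and
$N^*(z,r)$ have the law of $N_r$ and depend only on the lines which meet
$B(z,4r)$. We shall often sum \eqref{eq:N} over $z\in r\Z^2$; in doing so each
edge is counted at most $81$ times.

Let $U(0)=V(0)=0$, $U(y)-U(y-1)=u_y$ and $V(x)-V(x-1)=v_x$. The \emph{stream
function} is
\[
\psi(x,y)=U(\lfloor y\rfloor)-V(\lfloor x\rfloor),\qquad (x,y)\in\R^2 .
\]
When one passes from a unit square to an adjacent one, $\psi$ changes by $+1$ if
the edge crossed points to one's right, and by $-1$ otherwise. Let
$\mathcal H_L\ge1$ be the smallest number such that
\begin{equation}\label{eq:holder}
|U(k)-U(l)|,\ |V(k)-V(l)|\le\mathcal H_L\sqrt L\,\big(|k-l|/L\big)^{2/5},
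\qquad |k|,|l|\le10L.
\end{equation}
By Kolmogorov's continuity criterion, every moment of $\mathcal H_L$ is bounded
uniformly in $L$.

\section{Level curves of the stream function}
\label{sec:curves}

The scaling limit of $\psi$ is $g(y)-f(x)$, where $f,g$ are independent
two-sided Brownian motions. In this section we work with the limit.

A \emph{window} is an open interval $W=(\alpha,\beta)$. A \emph{crossing} of $W$
by a continuous function is a compact interval such that the function takes the
two values $\alpha,\beta$ at its ends and values in $W$ in its interior. Distinct
crossings of $W$ have disjoint interiors. We shall use two obvious facts. An
interval whose image contains $\overline W$ contains a crossing of $W$. An
interval whose image lies in $W$, and which meets a crossing of $W$, is contained
in that crossing.

A \emph{standard crossing} of $W$ is the path of $\alpha$ plus a
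three-dimensional Bessel process started at $0$, stopped on reaching $\beta$.
By Williams' path decomposition (see \cite[Chapter VII.4]{RY}), this is the law
of a Brownian motion started at or below $\alpha$, observed between its last
visit to $\alpha$ before hitting $\beta$ and that hitting time; this piece is
independent of the earlier part of the path.

\begin{lemma}\label{th:bessel}
Consider a standard crossing of $(\alpha,\beta)$ and a window
$W'=(\alpha',\beta')\subset(\alpha,\beta)$. The first and the last crossing of
$W'$ which it contains are standard crossings of $W'$. They are distinct, that
is, $W'$ is crossed more than once, with probability
\[
\frac{(\alpha'-\alpha)(\beta-\beta')}{(\beta'-\alpha)(\beta-\alpha')}.
\]
\end{lemma}

\begin{proof}
The case $\alpha'=\alpha$ is immediate. Otherwise, from a hitting time of
$\alpha'$ to the next visit to $\beta'$ the process is a Brownian motion
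conditioned not to hit $\alpha$. The conditioning does not affect the piece after
the last visit to $\alpha'$. By the strong Markov property, the upward crossings
of $W'$ are therefore standard and independent of their number. The formula is
the probability of hitting $\alpha'$ before $\beta$ from $\beta'$, computed with
the scale function $-1/(x-\alpha)$.
\end{proof}

Let $b\in(0,1/4)$ be a small constant, to be fixed below. For a large integer
$j$ put
\[
\delta=2^{-j/2},\qquad \Delta=\delta^{\,b},\qquad \zeta=\Delta\delta,\qquad
k=\lfloor j/1000\rfloor .
\]
For $W=(\alpha,\beta)$ let $W^+=(\alpha-\zeta,\beta+\zeta)$ and
$W^-=(\alpha+\zeta,\beta-\zeta)$. For a compact interval $J$ let $W(J)$ be the
interior of $g(J)$.

Given $y_0$, let $J(h)$ be the closure of the component of
$\{|g-g(y_0)|<h\}$ which contains $y_0$. Call $h$ a \emph{branching height} if
$g-g(y_0)$ hits $2h$ before $-h$ to the right of $y_0$, and hits $-2h$ before $h$
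to the left. In this case $W(J(2h))$ and $W(J(h))$ are centered at $g(y_0)$, have
lengths $4h$ and $2h$, and
\begin{equation}\label{eq:unique}
J(h)\text{ is the only crossing of }W(J(h))\text{ by $g$ inside }J(2h).
\end{equation}
Call $y_0$ \emph{good} if at least $k$ of the numbers
$4^{-l}\in[\delta,\sqrt\delta]$ are branching heights. There are at least
$j/8-1$ such numbers. Whether $h$ is branching is determined by $g$ on $J(2h)$,
and given $g$ on $J(h/2)$ it has probability at least $1/36$. Comparison with a
binomial variable gives, with $c$ independent of $b$,
\begin{equation}\label{eq:good}
\Prob(y_0\text{ is not good})\le e^{-cj}.
\end{equation}

Given a function $\varphi$, we say that a planar path \emph{holds} the pair of
intervals $(I,J)$ if it has a subpath on which $|\varphi(x)-g(y)|<\zeta$, whose
horizontal projection is contained in $I$ and whose vertical projection equals
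$J$.

\begin{lemma}\label{th:forced}
Let $j$ be large. Fix $g$, a good point $y_0$ and a compact interval
$J_0\supset J(2\sqrt\delta)$ with $|W(J_0)|\le1$. Let $\varphi$ be a standard
crossing of $W(J_0)^+$, defined on the interval $I_0$. There are a random
variable $\pi(y_0)\in[0,1]$ with mean at least $1/30$, and at least
$\pi(y_0)2^{k/20}$ crossings $I$ by $\varphi$ of one window of length
$\delta+2\zeta$, such that every path which holds $(I_0,J_0)$ meets all the
segments $I\times\{y_0\}$.
\end{lemma}

\begin{proof}
Choose $k$ branching heights as in the definition of a good point, and a chain
of intervals $J_0\supset J_1\supset\dots\supset J_m\ni y_0$ with
$|W(J_m)|=\delta$, made of steps of two kinds. There are $k$ \emph{branching
steps} $J(2h)\supset J(h)$, one for each chosen height. In the other steps the
length of the window is multiplied by at least $1-\Delta$. Shrinking the
intervals continuously, we obtain such a chain with $m\le Cj/\Delta$. It depends
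only on $g$, $y_0$ and $J_0$.

For $\sigma\in\{\text{first},\text{last}\}^k$ we now define
$I_0\supset\dots\supset I_m$ such that $\varphi$ on $I_s$ is a standard crossing
of $W(J_s)^+$. We also define when a step \emph{fails}, and check that if it does
not, a path which holds $(I_s,J_s)$ holds $(I_{s+1},J_{s+1})$. Write $W=W(J_s)$
and $W_1=W(J_{s+1})$.

In a step which is not branching, $I_{s+1}$ is the first crossing of $W_1^+$ in
$I_s$. The step fails if $I_s$ contains more than one crossing of $W_1^-$. By
Lemma~\ref{th:bessel} this has probability at most
$((\Delta|W|+2\zeta)/|W_1|)^2\le16\Delta^2$. Suppose it does not fail, and pass to
a subpath with vertical projection $J_{s+1}$. Its horizontal projection is mapped
by $\varphi$ into $W_1^+$ and contains the only crossing of $W_1^-$, which lies in
$I_{s+1}$. So this projection is contained in $I_{s+1}$.

In a branching step, let $I^-$ be the first crossing of $W^-$ in $I_s$. The step
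fails if there is another one, which again has probability at most $16\Delta^2$.
Let $I_{s+1}$ be the first or the last crossing of $W_1^+$ in $I^-$, as prescribed
by the corresponding entry of $\sigma$. If the step does not fail, the horizontal
projection of the subpath contains $I^-$. Hence a further subpath has horizontal
projection exactly $I_{s+1}$. Its vertical projection contains a crossing of
$W_1$ by $g$, which is $J_{s+1}$ by \eqref{eq:unique}. So the path holds
$(I_{s+1},J_{s+1})$. We say that the step \emph{splits} if the two choices of
$I_{s+1}$ differ. By Lemma~\ref{th:bessel} this has probability
$((h-2\zeta)/3h)^2\ge1/10$.

Call $\sigma$ \emph{fruitful} if no step fails and at least $k/20$ steps split.
The number of splitting steps is at most $k$ and has mean at least $k/10$, so it
is at least $k/20$ with probability at least $1/20$. The probability of a failure
is at most $Cj\Delta$, which tends to $0$. Thus the proportion $\pi(y_0)$ of
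fruitful sequences has mean at least $1/30$. If $\sigma'$ leads to the same $I_m$
as a fruitful $\sigma$, it must agree with $\sigma$ at all the splitting steps of
$\sigma$. Such $\sigma'$ form a proportion at most $2^{-k/20}$. So the fruitful
sequences give at least $\pi(y_0)2^{k/20}$ different intervals $I_m$.
\end{proof}

A path in $[-2,2]\times[1,2]$ from the bottom side to the top side is
\emph{flat} if the oscillation of $g(y)-f(x)$ along it is less than $\zeta$.

\begin{proposition}\label{th:overlap}
There are $a,b>0$ such that the following holds with probability tending to $1$
as $j\to\infty$. For every finite nonempty family of flat paths,
\[
\sum_Q\nu(Q)^2\ge2^{j(1/2+a)},
\]
where $Q$ runs over the closed dyadic squares of side $2^{-j}$ in
$[-2,2]\times[1,2]$ and $\nu(Q)$ is the proportion of the paths which meet $Q$.
\end{proposition}

\begin{proof}
Replacing $g$ by $g-g(1)$ we may assume $g(1)=0$. If $b$ is small, the following
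events have probability tending to $1$.
\begin{itemize}
\item[(a)] On the subintervals of $[-3,3]$ of length $\Delta^3$, both $f$ and $g$
oscillate by less than $\Delta/4$.
\item[(b)] On the subintervals of $[-3,3]$, $f$ oscillates by less than $\delta$
if the length is $\Delta\delta^2$, and by more than $2\delta$ if the length is
$\delta^2/\Delta$.
\item[(c)] $\max_{[1,2]}g>3\sqrt\Delta$.
\item[(d)] The points of $[1,2]$ which are not good have measure at most
$\Delta^3/2$.
\end{itemize}
Indeed (a) and (b) follow from the usual tail and small ball estimates with a
union bound, (c) is clear, and (d) follows from \eqref{eq:good}. Fix a $g$ which
satisfies its part of these conditions.

For $1\le i\le\Delta^{-1/2}$ let $W_i=(2i\Delta,(2i+1)\Delta)$, and let $J^i$ be
the first crossing of $W_i$ by $g$ in $[1,2]$. Let $Y_i$ be the set of good
$y_0\in J^i$ such that $g(y_0)$ lies in the middle half of $W_i$. By (a) and (d),
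$Y_i$ has measure at least $\Delta^3/2$. For $y_0\in Y_i$ we have
$J(2\sqrt\delta)\subset J^i$.

Take $x_0\in\Delta^3\Z\cap[-3,3]$ and condition on $f(x_0)$. Take $t\in\zeta\Z$
such that $\varphi=f+t$ satisfies $|\varphi(x_0)|\le\Delta$. There are at most
$C\Delta^{-3}\delta^{-1}$ such pairs $(x_0,t)$. Let $I^i$ be the first crossing of
$W_i^+$ by $\varphi$ to the right of $x_0$. It is standard, so
Lemma~\ref{th:forced} applies to $(I^i,J^i)$ and each $y_0\in Y_i$. Say that $i$
\emph{succeeds on the right} if the average of $\pi$ over $Y_i$ is at least
$1/60$, and there is only one crossing of $W_i^-$ between $x_0$ and the far end of
$I^i$. This has probability at least $1/60-2\zeta/\Delta\ge1/100$. Define success
on the left symmetrically.

Each of these events depends only on the piece of $\varphi$ between its hitting
times of the bottom and of the top of $W_i^+$, on the given side. So they are all
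independent. With probability at least
$1-C\Delta^{-3}\delta^{-1}\exp(-c\Delta^{-1/2})$, each pair $(x_0,t)$ has an index
$i=i(x_0,t)$ which succeeds on both sides. Assume this, and (a)--(d).

Now take a flat path. Choose $t\in\zeta\Z$ such that $|\varphi(x)-g(y)|<\zeta$
along it, and $x_0$ within $\Delta^3$ of its initial abscissa. By (a),
$|\varphi|\le\Delta$ between these two abscissae. Let $i=i(x_0,t)$ and stop the
path when it first reaches the upper end of $J^i$. Until then $\varphi(x)$ stays
below the top of $W_i^+$, so $x$ stays between the far ends of the left and the
right $I^i$. A final portion of the stopped path has vertical projection $J^i$.
Its horizontal projection is mapped into $W_i^+$ and contains a crossing of
$W_i^-$. By uniqueness of that crossing on each side, the path holds $(I^i,J^i)$
for the left or for the right $I^i$.

Divide the family into classes according to $x_0$, $t$ and this side. Consider a
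class which contains a proportion $\rho$ of the family. Let $\nu_1(A)$ be the
proportion of the family formed by the paths of this class which meet $A$. For
$y_0\in Y_i$, the intervals given by Lemma~\ref{th:forced} have disjoint interiors
and, by (b), lengths between $\Delta\delta^2$ and $\delta^2/\Delta$. So each of
them meets at most $3/\Delta$ dyadic intervals $D$ of length $\delta^2=2^{-j}$,
and each $D$ meets at most $3/\Delta$ of them. Hence
\[
\sum_D\nu_1(D\times\{y_0\})^2\ge c\rho^2\Delta^3\,\pi(y_0)2^{k/20}.
\]
Integrating over $Y_i$ we get
$\delta^2\sum_Q\nu_1(Q)^2\ge c\rho^2\Delta^62^{k/20}$. Now $\nu(Q)^2$ is at least
the sum of $\nu_1(Q)^2$ over the classes, and $\sum\rho^2\ge c\Delta^3\delta$ by
Cauchy--Schwarz. Therefore
\[
\sum_Q\nu(Q)^2\ge c\,\delta^{-1}\Delta^{9}\,2^{k/20}
\ge c\,2^{j(1/2-9b/2+1/20000)},
\]
and it suffices to take $b$ small.
\end{proof}

\section{Oscillation of harmonic functions}
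\label{sec:harm}

In this section $\theta$ is defined on $B(0,4L)$ and harmonic on $B(0,4L-1)$. We
write $\En=\En_{B(0,4L)}(\theta)$ and, for $r\le L/4$,
$Z_r=r\Z^2\cap B(0,3L)$. We first compare the moments of $N_r$. Put
\[
m(L)=\max\Big\{1,\ \max_{r\le L}\E[N_r]\Big\}.
\]

\begin{lemma}\label{th:moments}
For every $p>2$ we have $\Vert N_r\Vert_p\le C_p\,m(L)$ for all $r\le L$.
\end{lemma}

\begin{proof}
Let $\lambda=L/r\ge4$. By the maximum principle, for each integer
$l\in[\lambda,3\lambda]$ the quantity $\osc(0,L)$ is at most the oscillation on
$\{|z|=lr\}$, hence at most the sum of $\osc(z,r)$ over the $z\in Z_r$ with
$|z|=lr$. Summing over $l$ and using \eqref{eq:N},
\[
\lambda\osc(0,L)\le\sum_{z\in Z_r}\osc(z,r)
\le\Big(81\,r^{-1/2}\En\sum_{z\in Z_r}N(z,r)\Big)^{1/2}.
\]
So $N_L\le81\lambda^{-3/2}\sum_{z\in Z_r}N(z,r)$. Group the points $z=(ir,i'r)$
according to $i-i'$ and to $i$ modulo $9$. We obtain at most $C\lambda$ groups,
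each of at most $C\lambda$ independent variables. Rosenthal's inequality
\cite{Ros} states that
$\E(\sum X_i)^p\le C_p\big((\sum\E X_i)^p+\sum\E X_i^p\big)$ for independent
nonnegative $X_i$. It gives
\[
\Vert N_L\Vert_p\le C_p\big(\lambda^{1/2}\,\E[N_r]
+\lambda^{1/p-1/2}\Vert N_r\Vert_p\big).
\]
Fix $\lambda$ so large that the coefficient of $\Vert N_r\Vert_p$ is at most
$1/2$. The claim follows by induction on the scale, since $N_r\le4r^{3/2}$ covers
the scales below $\lambda$.
\end{proof}

Cut each unit square along the diagonal parallel to $(1,1)$ and extend $\theta$
affinely to the triangles. We only consider levels $t$ which are not values of
$\theta$ at lattice points. The set $\{\theta=t\}$ then consists of disjoint
simple polygonal lines, and meets each edge at most once. None of these lines is
closed. Otherwise $\theta-t$ would have one sign at all the inner ends, and the
opposite sign at all the outer ends, of the edges crossing it, against the
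maximum principle.

Let $\cR=[-2L,2L]\times[L,2L]$. By an \emph{arc} we mean a component of
$\{\theta=t\}\cap\cR$ which joins the bottom of $\cR$ to its top. Between two arcs
there is an arc of any intermediate level. Indeed the lines of that level in the
region between them end on the bottom or on the top, and have an odd number of
ends on the bottom.

\begin{lemma}\label{th:follow}
Let $K\ge1$ and $\zeta>0$. For every sufficiently large $n$ there are $\eta>0$ and
$L_0$ with the following property. Suppose that $L\ge L_0$, $\mathcal H_L\le K$,
$\En\le\eta\sqrt L$,
\begin{equation}\label{eq:besov}
\sum_{z\in Z_r}\osc(z,r)^2\le K(L/r)^{3/5}\qquad\text{for all }r\le L/4,
\end{equation}
and that there are two arcs whose levels differ by at least $1/5$. Then there are
at least $n/2$ arcs, with levels at mutual distance at least $1/(15n)$, on each of
which $\psi$ oscillates by at most $\zeta\sqrt L$.
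\end{lemma}

\begin{proof}
Here $C$ may depend on $K$. Put $H(r)=K\sqrt L(r/L)^{2/5}$.

\emph{A conjugate function.} Define $\Psi$ on the unit squares by requiring that,
across an edge, its increment is that of $\psi$ multiplied by the value of
$\theta$ at the head of the edge. Around a vertex $z$ these increments add up to
$\pm2(P\theta(z)-\theta(z))=0$, so $\Psi$ exists. Let $\Lambda(t)$ be the sum of
$|\theta(z)-\theta(z')|$ over the edges whose end values lie on opposite sides of
$t$. Then $\int\Lambda(t)\,dt=\En$. Across such an edge $\Psi-t\psi$ changes by at
most $|\theta(z)-\theta(z')|$. So $\Psi-t\psi$ oscillates by at most $\Lambda(t)$
on an arc of level $t$.

Divide the interval between the two given levels into $2n+1$ equal parts. In
every second part choose a level with $\Lambda\le15n\En$. We get
$t_0<\dots<t_n$ with $t_{i+1}-t_i\ge1/(15n)$. Choose successively arcs
$\Gamma_0,\ldots,\Gamma_n$ of these levels, so that each separates in $\cR$ the
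previous ones from the following ones. Let $\kappa_i$ be a value of
$\Psi-t_i\psi$ on $\Gamma_i$, and for $i<n$ put
$\xi_i=(\kappa_i-\kappa_{i+1})/(t_{i+1}-t_i)$. Define
\[
R(p,q)=\Psi(q)-\Psi(p)-\theta(q)\big(\psi(q)-\psi(p)\big).
\]
If $p\in\Gamma_i$ and $q\in\Gamma_{i+1}$, then $R(p,q)$ equals
$(\Psi-t_{i+1}\psi)(q)-(\Psi-t_i\psi)(p)+(t_{i+1}-t_i)\psi(p)$, whence
\begin{equation}\label{eq:xi}
|\psi(p)-\xi_i|\le15n\,|R(p,q)|+450n^2\En.
\end{equation}

\emph{An estimate on lines.} Let $\ell$ be a horizontal or vertical line with
half-integer coordinate. Let $O_\ell(r)$ be the sum of $\osc(z,r)$ over the
$z\in Z_r$ within distance $r$ of $\ell$. For a scale $r_1\le L/4$ put
$Y_\ell=\sum_{r\le r_1}H(r)O_\ell(r)$. We claim that for at most $n$ segments
$[p_i,q_i]\subset\ell\cap\cR$, with disjoint interiors and lengths at most $r_1$,
\begin{equation}\label{eq:young}
\sum_i|R(p_i,q_i)|\le CY_\ell+Cn\sqrt{\En}.
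\end{equation}
Let $\ell$ be horizontal, and let $\theta_x$ be the value of $\theta$ at the head
of the edge which crosses $\ell$ at $x\in\Z$. Then
$R(p_i,q_i)=\pm\sum_{x\in A_i}(\theta_x-\theta(q_i))v_x$, where the $A_i$ are
disjoint intervals of integers. A segment of length at most $1/2$ contributes at
most $C\sqrt{\En}$. For the others, split $A_i$ into maximal dyadic blocks $D$;
there are at most two of each length. Let $\theta_D$ be the value of $\theta_x$ at
the first point of $D$, and let $D_+$ be the right half of $D$. By telescoping,
\[
\sum_{x\in D}(\theta_x-\theta(q_i))v_x=
(\theta_D-\theta(q_i))\sum_{x\in D}v_x
+\sum_{D'\subset D}(\theta_{D'_+}-\theta_{D'})\sum_{x\in D'_+}v_x ,
\]
where $D'$ runs over the dyadic blocks of length at least $2$. Each $D'$ occurs
for at most one $i$ and one $D$, so by \eqref{eq:holder} the last sums contribute
at most $CY_\ell$ in total. If $[p_i,q_i]$ has length in $(r/2,r]$, the first
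terms contribute at most $CH(r)$ times the sum of the terms of $O_\ell(r)$ with
$z$ within $2r$ of the segment. Each term of $O_\ell(r)$ is used by a bounded
number of segments of such length. This proves \eqref{eq:young}.

By \eqref{eq:besov} and Cauchy--Schwarz,
$\sum_\ell O_\ell(r)\le Cr\sum_{z\in Z_r}\osc(z,r)\le CL(L/r)^{3/10}$. Therefore
\begin{equation}\label{eq:Y}
\sum_\ell Y_\ell\le CL^{3/2}(r_1/L)^{1/10}.
\end{equation}

\emph{A grid.} Fix a power of two $\varrho<1/4$ so small that, for large $L$,
$\psi$ oscillates by at most $\zeta\sqrt L/6$ on subsets of $\cR$ of diameter
$2\varrho L$. Divide $\cR$ into horizontal strips of width $\varrho L$, and also
into vertical ones. By \eqref{eq:Y} each strip contains a line with
$Y_\ell\le C\varrho^{-1}\sqrt L(r_1/L)^{1/10}$. These lines divide $\cR$ into cells
of diameter at most $2\varrho L$, and divide each other into at most
$C\varrho^{-2}$ segments, which we call sides.

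Fix a side. Since the arcs are ordered, the indices of those which meet it form
an interval. For each such $i$ except the largest, the side contains a segment
$[p_i,q_i]$ from $\Gamma_i$ to $\Gamma_{i+1}$ whose interior lies between these
two arcs. These segments have disjoint interiors. Discard the largest index, the
indices whose segment is longer than $r_1$, and those with
$|R(p_i,q_i)|>\zeta\sqrt L/(90n)$. Do this for all sides. By \eqref{eq:young}, the
number of discarded indices is at most
\[
C\varrho^{-2}\Big(1+\frac L{r_1}+\frac{n}{\zeta\varrho}\Big(\frac{r_1}L\Big)^{1/10}
+\frac{n^2\sqrt{\En}}{\zeta\sqrt L}\Big).
\]
Fix first $r_1/L$ small, then $n$ large, then $\eta\le1$ with
$450n^2\eta\le\zeta/6$, and finally $L_0$ large. The number above is then at most
$n/2$.

Let $i$ be an index which was not discarded. Any point of $\Gamma_i$ lies in a
cell one of whose sides meets $\Gamma_i$. By \eqref{eq:xi} this side contains a
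point where $|\psi-\xi_i|\le\zeta\sqrt L/3$. So $|\psi-\xi_i|\le\zeta\sqrt L/2$ on
the whole of $\Gamma_i$.
\end{proof}

\begin{theorem}\label{th:energy}
For every $p<\infty$, $\ \sup_r\E[N_r^p]<\infty$.
\end{theorem}

\begin{proof}
By Lemma~\ref{th:moments} it suffices to show that $m(L)$ is bounded. Suppose it
is not, and let $L\to\infty$ along scales with $m:=m(L)=\E[N_L]$, so that
$m\to\infty$. By Lemma~\ref{th:moments} and the Paley--Zygmund inequality,
$\Prob(N_L>m/2)\ge c_0>0$. Let $\eps=\min\{a/2,1/10\}$, with $a$ as in
Proposition~\ref{th:overlap}. Use Lemma~\ref{th:moments} with $p>2/\eps$ and a
union bound. We find $K_0$, independent of $L$, such that with probability at
least $1-c_0/2$
\[
N(z,r)\le K_0\,m\,(L/r)^\eps\qquad\text{for all }r\le L/4,\ z\in Z_r .
\]
When both events occur there is a $\theta$ with $\osc(0,L)=1$ and
\begin{equation}\label{eq:contra}
\En\le\frac{2\sqrt L}m,\qquad
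\sum_{z\in Z_r}\osc(z,r)^2\le162K_0(L/r)^{1/2+\eps}\quad(r\le L/4),
\end{equation}
the second inequality being a consequence of the first and of \eqref{eq:N}.

Choose five levels taken by $\theta$ in $[-L,L]^2$, at mutual distance at least
$1/5$. As level lines are not closed, for each of them a line joins $[-L,L]^2$ to
the boundary of $[-2L,2L]^2$. Two of these lines reach it first on the same side.
The maps $z\mapsto-z$ and $(x,y)\mapsto(y,x)$ preserve the law of the environment
and the triangulation, and generate a group which is transitive on the four
sides. Hence, with probability at least $c_0/8$, some $\theta$ satisfies
\eqref{eq:contra} and has two arcs whose levels differ by at least $1/5$.

Fix $K\ge162K_0$ such that $\Prob(\mathcal H_L>K)\le c_0/32$ for all $L$. Fix $j$
so large that the conclusion of Proposition~\ref{th:overlap} has probability at
least $1-c_0/32$, and that
\begin{equation}\label{eq:j}
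1800K\,2^{j(1/2+\eps)}+32<2^{j(1/2+a)}.
\end{equation}
Let $\zeta$ be the corresponding parameter of Section~\ref{sec:curves}. By
Donsker's theorem, for large $L$ we can couple the environment with $(f,g)$ so
that, with probability at least $1-c_0/32$,
\[
|L^{-1/2}\psi(Lx,Ly)-g(y)+f(x)|\le\zeta/5\qquad\text{on }[-2,2]^2 .
\]
All these events occur together with positive probability. Apply
Lemma~\ref{th:follow} with $\zeta/2$ and a fixed large $n\ge2^j$. This is allowed
for large $L$, because $2/m\to0$. After division by $L$, the arcs which it
provides are flat.

Let $r=2^{-j}L$. If $z$ is the lower left corner of the square $LQ$, at most
$15n\osc(z,r)+1$ of our arcs meet this square. So $\nu(Q)\le30\osc(z,r)+2/n$.
There are $4^{j+1}$ squares $Q$. By \eqref{eq:contra}, $\sum_Q\nu(Q)^2$ is at most
the left hand side of \eqref{eq:j}. This contradicts
Proposition~\ref{th:overlap}.
\end{proof}

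\section{Mean maximal deviation and walk dimension}
\label{sec:maxdev}

Given $L$, let $K=K_L$ be the smallest number not less than $\mathcal H_L$ such
that
\[
N^*(z,r)\le K\max\{r/L,L/r\}^{1/10}
\]
for all scales $r$ and all $z\in r\Z^2$ with $|z|\le50\max\{r,L\}$. For each $r$
there are at most $C\max\{1,L/r\}^2$ such points. Bounding the $p$-th power of a
supremum by the sum of the $p$-th powers, with $p>20$, we get from
Theorem~\ref{th:energy}
\begin{equation}\label{eq:K}
\sup_L\E[K_L^p]<\infty\qquad\text{for all }p<\infty .
\end{equation}
Put $\phi(s)=Ks^{-1/2}\max\{s/L,L/s\}^{1/10}$ for $s>0$. For the boxes above and
for $P^*$-harmonic functions, \eqref{eq:N} gives
\begin{equation}\label{eq:phi}
\osc(z,r)^2\le\phi(r)\,\En_{B(z,4r)} .
\end{equation}

\subsection{Green function}

Let $G(z_0,z)=\sum_{n\ge0}\Pq_{z_0}(S_n=z)$. For fixed $z_0$, let $G_R(z)$ be the
mean number of visits to $z$ before the exit from $B(z_0,R)$. It vanishes outside
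this box, and inside it satisfies $G_R-P^*G_R=\mathbf 1_{\{z_0\}}$.

\begin{lemma}\label{th:levels}
For every nonempty set $A$, $\ \En_A(G_R)\le4\osc_AG_R$. In particular $G_R$
varies by at most $4$ along an edge.
\end{lemma}

\begin{proof}
Let $\alpha\ge0$ and $\beta$ be the extreme values of $G_R$ on $A$. Let $\Phi$ be
the $C^1$ convex function which vanishes on $(-\infty,\alpha]$ and has second
derivative $\mathbf 1_{[\alpha,\beta]}$. Since $P^*$ is doubly stochastic and
$\Phi'(0)=0$, the sum over $z,z'$ of
\[
P^*(z,z')\big[\Phi(G_R(z'))-\Phi(G_R(z))-\Phi'(G_R(z))(G_R(z')-G_R(z))\big]
\]
equals $\Phi'(G_R(z_0))\le\beta-\alpha$. All terms are nonnegative, and an edge
inside $A$ contributes a quarter of its squared increment. For the last
assertion take for $A$ the two ends of the edge.
\end{proof}

\begin{proposition}\label{th:green}
If $|z_0|\le9L$, then $G(z_0,z)\le C\phi(1+|z-z_0|)$ for all $z$. In particular
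$\E[G(0,z)]\le C(1+|z|)^{-1/2}$.
\end{proposition}

\begin{proof}
For $r=1/2,1,2,\ldots$ let $\omega(r)$ be the oscillation of $G_R$ on the annulus
$\{16r\le|z-z_0|\le32r\}$. For $1\le r\le R/64$, cover this annulus by a bounded
number of boxes $B(z,r)$, $z\in r\Z^2$. Then \eqref{eq:phi} and
Lemma~\ref{th:levels} give
\[
\omega(r)^2\le C\phi(r)\big(\omega(r/2)+\omega(r)+\omega(2r)\big).
\]
Also $\omega(r)\le Cr$ for all $r$. So, for a suitable constant $C_1$, the numbers
$w(r)=\omega(r)/(C_1\phi(r))$ satisfy
\[
w(r)^2\le\max\{w(r/2),w(r),w(2r)\},\qquad w(1/2)\le1,\qquad w(r)\le Cr^{3/2}.
\]
Suppose that $r$ is the smallest scale with $w(r)\ge2$. Then $w(2r)\ge w(r)^2$,
and inductively $w(2^lr)\ge2^{2^l}$ as long as $2^lr\le R/64$. This contradicts
the polynomial bound if $R$ is large enough in terms of $r$. Hence for each fixed
$r$ we have $\omega(r)\le2C_1\phi(r)$ for all large $R$.

By Lemma~\ref{th:levels}, $G_R-G_R(z_0)$ has a pointwise limit $h$ along a
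subsequence. Since $\sum_{r'\ge r}\phi(r')\le C\phi(r)$, the function $h$ has a
limit at infinity. After subtracting this limit, $|h(z)|\le C\phi(1+|z-z_0|)$.
As $h-P^*h=\mathbf 1_{\{z_0\}}\ge0$, the minimum principle gives $h\ge0$. The same
principle, applied to $h-G_R$ on $B(z_0,R)$, gives $G_R\le h$ for every $R$. This
proves the first claim. For the second take $L$ comparable to $1+|z|$ and use
\eqref{eq:K}.
\end{proof}

\subsection{Walk dimension}

\begin{proposition}\label{th:exit}
Let $|z_0|\le L$ and let $\tau$ be the exit time from $B(z_0,8L)$. Then
\[
cK^{-43}L^{3/2}\le\Eq_{z_0}[\tau]\le\max_z\Eq_z[\tau]\le CKL^{3/2}.
\]
\end{proposition}

\begin{proof}
The upper bound follows by summing Proposition~\ref{th:green} over the box. Since
$\tau\ge1$, for the lower bound we may assume $L\ge C_2K^{20}$, with $C_2$ as large
as we wish. Write $G$ for $G_{8L}$, so that $\Eq_{z_0}[\tau]=\sum_zG(z)$. Let $\mu$
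be the maximum of $G$ on $\{|z-z_0|\ge L\}$. We first prove that
\begin{equation}\label{eq:mu}
\mu\ge cK^{-3}L^{-1/2}.
\end{equation}

Let $\chi(z)=\chi_0((z-z_0)/L)$, where $\chi_0$ is a fixed smooth function equal to
$1$ on $[-2,2]^2$ and to $0$ outside $[-3,3]^2$. By Taylor's formula, with
$z=(x,y)$,
\[
1=\sum_zG(z)(\chi-P\chi)(z)\le C\mu
+\Big|\sum_zu_y\,G\,\partial_1\chi\Big|+\Big|\sum_zv_x\,G\,\partial_2\chi\Big|.
\]
The two sums are alike, and we treat the first. Let $F=G\,\partial_1\chi$ and
$F_r(z)=F(r\lfloor z/r\rfloor)$, so that
$F=F_{L/8}+\sum_{2\le r\le L/8}(F_{r/2}-F_r)$. The term of index $r$ is constant
on the dyadic blocks of side $r/2$. On such a block it is bounded by the
oscillation of $F$ on a box $B(z,r)$, $z\in r\Z^2$, while by \eqref{eq:holder} the
sum of $u_y$ over the block is at most $rK\sqrt L(r/L)^{2/5}$ in absolute value.

At most $C(L/r)^2$ of these boxes meet the support of $F$. On each of them $F$
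oscillates by at most $CL^{-1}\osc(z,r)+C\mu rL^{-2}$, where $\osc(z,r)$ refers to
$G$. By Lemma~\ref{th:levels} the energy of $G$ on $\{|z-z_0|\ge L\}$ is at most
$4\mu$. So \eqref{eq:phi} and Cauchy--Schwarz give
$\sum_z\osc(z,r)\le C(L/r)\sqrt{\phi(r)\mu}$. The term of index $r$ thus
contributes at most
\[
CK\sqrt L\,(r/L)^{2/5}\Big(\sqrt{K\mu}\,L^{-1/4}(L/r)^{3/10}+\mu\Big).
\]
The term $F_{L/8}$ contributes at most $CK\mu\sqrt L$. Summing over $r$,
\[
1\le CK^{3/2}\big(\mu\sqrt L\big)^{1/2}+CK\mu\sqrt L,
\]
which proves \eqref{eq:mu}.

By the maximum principle, every connected component of $\{G\ge\mu\}$ contains
$z_0$. So there is a lattice path across $\{L/2\le|z-z_0|\le L\}$ on which
$G\ge\mu$. For $r\le L/32$ it meets at least $cL/r$ boxes $B(z,r)$, $z\in r\Z^2$.
By Proposition~\ref{th:green} and Lemma~\ref{th:levels}, the energy of $G$ on
$\{|z-z_0|\ge L/4\}$ is at most $CKL^{-1/2}$. If $G$ oscillated by at least $\mu/2$
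on each of these boxes, \eqref{eq:phi} would give
\[
(L/r)\,\mu^2\le C\phi(r)KL^{-1/2}=CK^2L^{-1}(L/r)^{3/5}.
\]
By \eqref{eq:mu} this forces $L/r\le CK^{20}$. Hence, for some $r\ge cLK^{-20}$,
we have $G\ge\mu/2$ on a whole box of radius $r$. Therefore
$\Eq_{z_0}[\tau]\ge r^2\mu/2\ge cK^{-43}L^{3/2}$.
\end{proof}

\begin{corollary}\label{th:dw}
For $n\ge1$ we have $cn^{3/2}\le\E[T_n]\le Cn^{3/2}$. Moreover, for almost every
environment, $\Eq_0[T_n]=n^{3/2}(\log n)^{o(1)}$. Thus the walk dimension is $3/2$.
\end{corollary}

\begin{proof}
By monotonicity it is enough to consider $n=8L$. The first claim follows from
Proposition~\ref{th:exit} and \eqref{eq:K}. By \eqref{eq:K} and the
Borel--Cantelli lemma, for each $\eps>0$ almost surely $K_{2^l}\le l^\eps$ for all
large $l$. This gives the second claim.
\end{proof}

\subsection{Maximal deviation}

\begin{theorem}\label{th:upper}
For every $p>0$ and $n\ge1$, $\ \E[D_n^p]\le C_p\,n^{2p/3}$.
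\end{theorem}

\begin{proof}
Choose $L$ with $n^{2/3}\le L<2n^{2/3}$. By the Markov property,
$\Eq_{z_0}[\tau]\le s+\Pq_{z_0}(\tau>s)\max_z\Eq_z[\tau]$ for all $s\ge0$. So
Proposition~\ref{th:exit} yields
\begin{equation}\label{eq:slow}
\Pq_{z_0}\big(\tau>cK^{-43}n\big)\ge cK^{-44},\qquad|z_0|\le L.
\end{equation}
Let $\lambda$ be a large integer. By \eqref{eq:K} and a union bound, for every $q$
the following holds with probability at least $1-C_q\lambda^{-q}$: the variable
$K_L$ is at most $\lambda^{1/100}$ for all translates of the environment by points
of $L\Z^2\cap B(0,9\lambda L)$. Fix such an environment.

Cut the trajectory into stages, each of which ends when the walk is at distance
more than $8L$ from the point where the stage began. If $D_n>9\lambda L$, the first
$\lambda$ stages are completed by time $n$. They all begin in $B(0,9\lambda L)$.
By \eqref{eq:slow}, given the past, each of them lasts more than
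$c\lambda^{-0.43}n$ with probability at least $c\lambda^{-0.44}$. Compare with a
binomial variable. Except with probability $\exp(-c\lambda^{0.56})$, the total
duration is at least $c\lambda^{0.13}n$, which exceeds $n$ for large $\lambda$.
Hence $\Prob(D_n>9\lambda L)\le C_q\lambda^{-q}$ for all $q$, uniformly in $n$.
\end{proof}

\section{Mean distance and mean maximal span}
\label{sec:dist}

We now return to \eqref{eq:clock}. One half of the heuristic relation between the
two components holds exactly.

\begin{lemma}\label{th:CR}
$\E\big[(S_n^x)^2\big]\,\big(\E[M_n^y]+1\big)\ge n^2/4$.
\end{lemma}

\begin{proof}
Let $\E_s$ refer to the model in which the $u_y$ are independent with mean
$s\in(-1,1)$. By translation invariance and double stochasticity,
\[
\E_s\big[u_{S_i^y}\big]=\sum_z\E_s\big[P^i(-z,0)\,u_0\big]=s .
\]
So $\E_s[S_n^x]=ns/2$. Let $A=\{y:L_n(y)>0\}$. The set $A$ and the directions
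$u_y$, $y\in A$, can be read from the trajectory. The law of the first $n$ steps
has density $\prod_{y\in A}(1+su_y)$ with respect to the case $s=0$.
Differentiating at $s=0$,
\[
\frac n2=\E\Big[S_n^x\sum_{y\in A}u_y\Big].
\]
Under $\Prob$, when the walk steps along a horizontal line for the first time,
the direction of the step is a fair sign independent of the previous steps. Thus
$\sum_{y\in A}u_y$ is a martingale in $n$, and its second moment is
$\E[\#A]\le\E[M_n^y]+1$. We conclude by Cauchy--Schwarz.
\end{proof}

\begin{theorem}\label{th:all}
Let $X_n$ be any of $|S_n^x|$, $|S_n^y|$, $D_n^x$, $D_n^y$, $M_n^x$, $M_n^y$. For
every $p>0$ and $n\ge1$,
\[
c_p\,n^{2p/3}\le\E[X_n^p]\le C_p\,n^{2p/3}.
\]
\end{theorem}

\begin{proof}
The two components have the same law, and $|S_n^x|\le D_n^x\le M_n^x\le2D_n$. So
the upper bounds follow from Theorem~\ref{th:upper}. Lemma~\ref{th:CR} then gives
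$\E[(S_n^x)^2]\ge cn^{4/3}$. Since $\E[(S_n^x)^4]\le Cn^{8/3}$, the Paley--Zygmund
inequality yields $\Prob(|S_n^x|\ge cn^{2/3})\ge c$. This implies all the lower
bounds.
\end{proof}

\begin{corollary}
The mean square displacement of the continuous time walk of \cite{LTV} lies
between $ct^{4/3}$ and $Ct^{4/3}$ for all $t\ge1$.
\end{corollary}

\begin{proof}
That walk is $S$ evaluated at an independent Poisson process of constant rate,
whose moment of order $4/3$ at time $t\ge1$ is comparable to $t^{4/3}$.
\end{proof}

\section{Final remarks}
\label{sec:fr}

On the comb the vertical component drives the horizontal one and is, to leading
order, unaffected by it; the exponents are $1/2$ and $1/4$ \cite{Ber}. On the
Manhattan lattice the influence is mutual, and both exponents are $2/3$. Our
proof needs the randomness of both families of lines. In the layered medium of
\cite{MdM} the level curves of the stream function are parallel straight lines,
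and Proposition~\ref{th:overlap} fails. The strict inequality $a>0$ in that
proposition is what allows bounds up to constants, with no factor $n^{o(1)}$.

We have determined orders of magnitude only. The constants come from an argument
by contradiction, and we do not prove that $n^{-4/3}\E[|S_n|^2]$ converges. Under
$\Prob$ the increments of the walk are stationary, so Theorem~\ref{th:all} and
Kolmogorov's criterion show that the interpolated processes
$(n^{-2/3}S_{nt})_{t\ge0}$ are tight and that no limit point is identically zero.
The uniqueness of the limit, and a description like the one available for the
comb, remain open.

With fractal dimension $2$ and walk dimension $3/2$, the Einstein relation would
give spectral dimension $8/3$, that is, return probabilities of order $n^{-4/3}$.
The decay of the Green function in Proposition~\ref{th:green} agrees with this
value, but we have no estimate at fixed times. Finally, Sections~\ref{sec:curves}
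and \ref{sec:harm} rely on planarity, and say nothing about the logarithmic
correction conjectured in \cite{LTV} for the three-dimensional lattice.

\end{document}
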